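\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Comp}{Comp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}
\title[The monodromy conjecture in the wild case]{The monodromy conjecture for wildly ramified semi-abelian varieties}
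\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Halle and Nicaise showed that the pole $c$ of the motivic zeta function of a tamely ramified abelian variety yields a tame monodromy eigenvalue $\exp(2\pi ic)$. We study this statement for arbitrary semi-abelian varieties in residue characteristic $p$. For odd $p$, we prove it whenever wild inertia moves only an ordinary part of the semi-abelian reduction. In general it fails for every $p$, even for the full inertia group and up to roots of unity of $p$-power order. We locate the missing eigenvalues on the N\'eron component groups. For every jump $j$ of every semi-abelian variety, the prime-to-$p$ part of $\exp(2\pi ij)$ is a monodromy eigenvalue on the special fiber of the N\'eron model over a tame extension. The same holds for $c$, unless tame monodromy has an eigenvalue of order $4$, $6$, $10$, $12$, $18$ or $30$ in degree one. This proviso cannot be omitted.
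\end{abstract}

\maketitle

\section{Introduction}
Throughout, $K$ is a field that is complete for a discrete valuation, and its residue field $k$ is algebraically closed of characteristic $p>0$. Let $\N'$ be the set of positive integers not divisible by $p$. For $d\in\N'$, let $K(d)$ be the extension of $K$ of degree $d$. The union of these fields is the tame closure $K^t$. We choose a topological generator $\sigma$ of its Galois group and a prime $\ell\neq p$.

To a semi-abelian $K$-variety $G$ of dimension $g$, Halle and Nicaise \cite{HN} attach the \emph{motivic zeta function}
$$Z_G(T)=\sum_{d\in\N'}[\cG(d)_s]\,\LL^{ord_G(d)}T^d\ \in\mathcal{M}_k[[T]].$$
Here $\mathcal M_k$ is the localized Grothendieck ring of varieties, $\cG(d)_s$ is the special fiber of the N\'eron model of $G(d)=G\times_KK(d)$, and $ord_G(d)$ is the colength of the base change map on Lie algebras. Their main theorem concerns tamely ramified abelian varieties, and it has two halves. The first says that $Z_G(\LL^{-s})$ is rational, with a single pole $s=c$. The second is a global analog of the monodromy conjecture of Denef and Loeser: $\exp(2\pi ic)$ is an eigenvalue of $\sigma$ on $H^g(G\times_KK^t,\Q_\ell)$. They ask what happens for semi-abelian varieties and under wild ramification.

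The first half was extended to tamely ramified semi-abelian varieties and to Jacobians in \cite{HNbook}. The pole is then the tame base change conductor $c=c_{tame}(G)$, the sum of the jumps of Edixhoven's filtration \cite{Ed}. Overkamp and Vanni \cite{OV} proved rationality for all tori and for abelian varieties with potentially totally multiplicative reduction. The second half was sharpened in \cite{HNjumps}, where the order of the pole is matched with the size of a Jordan block. As far as we know, it has been available only under tame ramification. There is an evident obstacle: the tame $H^1$ of a wildly ramified elliptic curve is zero.

The subject of this paper is the second half, for arbitrary $G$. The first half is needed to speak of the pole, and we deduce it from our preparations (Proposition \ref{prop-pole}). Our results on monodromy are collected in Theorem \ref{thm-main} and Section \ref{subsec-ex}.

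We first ask when the statement survives as it stands. Let $S$ be the semi-abelian reduction of $G$ over a finite extension, and let $S_0$ be the largest semi-abelian subvariety of $S$ fixed by wild inertia. We say that $G$ has \emph{ordinary wild part} if $S/S_0$ is ordinary. This covers all tamely ramified $G$, all tori, and all $G$ with potentially ordinary reduction. For such $G$ and odd $p$, we prove that $\exp(2\pi ic)$ is an eigenvalue of $\sigma$ on the cohomology of $G\times_KK^t$, in degree $g$ if $G$ is abelian. It has a Jordan block whose size is the order of the pole. For $p=2$ we get an eigenvalue up to sign.

Some hypothesis is necessary. For every $p$ and every prime $n>p+1$, we give a Jacobian on whose cohomology the Galois group acts through $\Z/p\Z$, although $n$ divides the denominator of $c$. So it does not help to replace $K^t$ by a separable closure, or to disregard roots of unity of $p$-power order.

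We then ask where these eigenvalues have gone. The coefficient of $T^d$ in $Z_G(T)$ is a motivic integral over the bounded part $G(d)^b$ of \cite{HN}. This rigid group has a smooth formal model with special fiber $\cG(d)_s$, so it has the cohomology of $\cG(d)_s$. Let $d$ be sufficiently divisible. With no hypothesis on $G$, we prove that for every jump $j$ the prime-to-$p$ part of $\exp(2\pi ij)$ is an eigenvalue of $\sigma$ on $H^0$ or $H^1$ of $\cG(d)_s$. The eigenvalues that the Tate module misses come from the components of order $p$. It follows that the prime-to-$p$ part of $\exp(2\pi ic)$ is always a product of $g$ eigenvalues. It is itself an eigenvalue on $H^*(\cG(d)_s,\Q_\ell)$, unless $\sigma$ has an eigenvalue on $H^1(G\times_KK^t,\Q_\ell)$ whose order lies in
$$\mathcal E=\{4,6,10,12,18,30\}.$$
This exception never occurs for $p=2$. An example with order $4$ shows that it cannot be removed in general. We do not treat the other five orders.

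Two constructions underlie the proofs. The first gives coordinates that describe the formal groups of all the $\cG(d)$ at once. It uses Cartier's $p$-typical curves and a Euclidean algorithm modeled on those for additive polynomials in Tits's theory of wound groups \cite[App.~B]{CGP} and in \cite{DK}. The comparison with a Weil restriction goes back to \cite{Ed}, and for wild extensions it is also the starting point of \cite{OV}. The second construction is in effect a N\'eron model over a root stack, as considered by Chiodo \cite{Ch} in the tame case. Our root stack may have order divisible by $p$, and the new components arise as fixed points of an infinitesimal group $\mu_q$.

\bigskip
The paper is organized as follows. Section \ref{sec-prelim} lists the known facts that we use. The coordinates are constructed in Section \ref{sec-curves}, and applied to N\'eron models in Section \ref{sec-neron}. Section \ref{sec-mon} relates the jumps of an arbitrary $G$ to monodromy, and Section \ref{sec-ord} treats ordinary wild parts. Section \ref{sec-zeta} contains the main theorem and the counterexamples.

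\section{Preliminaries}\label{sec-prelim}
\subsection{Notation}
Let $R$ be the valuation ring of $K$ and $\pi$ a uniformizer. The valuation $v$ of every valued extension $E$ of $K$ is normalized by $v(\pi)=1$, and its ring is $R_E$. We put $R(d)=R_{K(d)}$. For $a\in\Q$, let $\tau(a)$ be the denominator of $a$ and $\tau'(a)$ its prime-to-$p$ part. The $n$-th cyclotomic polynomial is $\Phi_n$.

We fix a semi-abelian $K$-variety $G$ of dimension $g$, and a finite Galois extension $L/K$, with group $\Gamma$, over which $G$ has semi-abelian reduction. The letter $P$ stands for the wild inertia group and for its image in $\Gamma$. Let $\cS$ be the identity component of the N\'eron model of $G_L$. We put
$$S=\cS_s,\qquad S_0=(S^P)^o_{red},\qquad b=\dim S_0.$$

\begin{definition}
We say that $G$ has ordinary wild part if the formal group of $S/S_0$ is a formal torus.
\end{definition}

Let $t(d)$ be the toric rank of the reduction of the abelian part of $G(d)$, and put $t_{tame}=\max_{d\in\N'}t(d)$.

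\subsection{N\'eron models and Tate modules}
For a discretely valued extension $E$ of $K$, let $\cG_E^{lft}$ be the N\'eron $lft$-model of $G_E$. Its component group is finitely generated, and the torsion components form the N\'eron model $\cG_E$ \cite[3.5, 3.7]{HN}. For $E=K(d)$ we write $\cG(d)$. We put $\Comp(G(d))=\pi_0(\cG(d)^{lft}_s)$, and we let $\phi(d)$ be the order of its torsion subgroup. We use the following facts.

(N1) The formation of $\cG_E^{lft}$ commutes with completion and unramified extension. If $E\supset L$ then $\cG_E^o=\cS\times_{R_L} R_E$ \cite[7.4, 10.1]{BLR}. If $E$ is complete, then $R_E[[T]]$ is a filtered colimit of smooth $R_E$-algebras by Popescu's theorem \cite[07GC]{St}, and hence
$$\cG_E^{lft}(R_E[[T]])=G(R_E[[T]][1/\pi]).$$

(N2) The base change morphism $\cG(d)_s\to\cG(dm)_s$ has a smooth connected unipotent kernel, and its image is the fixed locus of $\sigma^d$ \cite[4.8]{HN}. The map
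$$\Lie\cG(1)\otimes_RR(d)\to\Lie\cG(d)$$
has colength $ord_G(d)$. As $d$ becomes more divisible, the valuations of its elementary divisors converge to the jumps of $G$ \cite[4.10]{HN}, \cite[\S2]{OV}.

(N3) Put $V=(V_\ell G)^P$. Then $\bigwedge^iV^\vee$ is an equivariant direct summand of $H^i(G\times_KK^t,\Q_\ell)$, with equality for $i=1$. We have $V^{\sigma^d}=V_\ell\,\cG(d)^o_s$. The operator $N=\sigma^{[L:K]}-1$ on $V$ has kernel $V_\ell S_0$. Its image lies in the Tate module of the maximal torus of $S_0$, and $\dim(NV)^{\sigma^d}=t(d)$. These statements follow from \cite[IX.2--4]{SGA7}, applied to the abelian part of $G$.

(N4) Let $\varphi$ be an automorphism of a semi-abelian $k$-variety $B$ with $\varphi^d=1$, where $d\in\N'$. Let $\zeta\in k$ and $\xi\in\overline{\Q}_\ell$ be any primitive $d$-th roots of unity. If the eigenvalues of $\varphi$ on $\Lie B$ are the $\zeta^{a_i}$, then $\prod_i(X-\xi^{a_i})$ divides the characteristic polynomial of $\varphi$ on $V_\ell B$. The latter has integer coefficients \cite[5.11]{HN}.

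The next lemma adapts arguments from \cite{HN} and \cite{HNjumps}.

\begin{lemma}\label{lem-jordan}
Let $m$ be the order of $\det(\sigma\,|\,\Lie S_0)$. Every primitive $m$-th root of unity $\theta\in\overline\Q_\ell$ is an eigenvalue of $\sigma$ on $\bigwedge^bV$, with a Jordan block of size $t_{tame}+1$.
\end{lemma}
\begin{proof}
Put $t=t_{tame}=\dim NV$ and extend scalars to $\overline\Q_\ell$. Choose a decomposition $V=C\oplus NV\oplus C'\oplus V'$, stable under the semisimple part of $\sigma$, such that $NV\oplus C'$ is the Tate module of the maximal torus of $S_0$ and $NV\oplus C'\oplus V'=\ker N$. Apply (N4) to the toric and abelian parts of $S_0$. This gives $\eta\in\bigwedge^*V'$ such that $\det(NV)\wedge\det C'\wedge\eta$ is an eigenline in $\bigwedge^bV$ with eigenvalue $\theta$. If $N$ acts as a derivation, this line is the image of $\det C\wedge\det C'\wedge\eta$ under $N^t$. Finally, $N^{t+1}=0$ on $\bigwedge^bV$.
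\end{proof}

\section{Curves in formal groups}\label{sec-curves}
\subsection{Admissible fields}
For a valued field $E$ we put $\gr E=\bigoplus_r\{v\geq r\}/\{v>r\}$. Thus $\gr K=k[\bar\pi,\bar\pi^{-1}]$. We call a complete discretely valued extension $E$ of $K$ \emph{admissible} if the fraction field of $\gr E$ is separable over $k(\bar\pi)$. Equivalently, $\bar\pi$ is not a $p$-th power in it. Admissibility is preserved by finite tamely ramified extensions. It is also preserved by \emph{Gauss extensions}, that is, completions of $E(z_1,\ldots,z_n)$ for a Gauss valuation with prescribed values $v(z_i)\in\Q$.

Consider finitely many pairs $(c_i,q_i)$, where the $c_i$ are vectors over $\gr K$ and the $q_i$ are powers of $p$. We call this family \emph{anisotropic} if the equation $\sum c_ia_i^{q_i}=0$ has only the trivial solution in $\gr K$.

\begin{lemma}\label{lem-adm}
Let $E$ be admissible.
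\begin{enumerate}
\item For an anisotropic family, $\sum c_ia_i^{q_i}=0$ has only the trivial solution in $\gr E$.
\item Let $M/K$ be separable of degree $m$, with uniformizer $\pi_M$, and let $a_0,\ldots,a_{m-1}\in E$. The least valuation of $\sum a_i\pi_M^i$ in the factors of $M\otimes_KE$ is $\min_i(v(a_i)+i/m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A non-trivial solution lies in a smooth $k(\bar\pi)$-algebra in which some $a_i$ is a unit. Specializing, we get one in a finite separable extension of $k(\bar\pi)$. Let $(\theta_r)$ be a basis of this extension and put $q=\max q_i$. Raising a basis to a $p$-power gives a basis, so we can write $a_i=\sum_ra_{ir}\theta_r^{q/q_i}$. Then $\sum_ic_ia_{ir}^{q_i}=0$ for every $r$. Clearing denominators gives a contradiction.

(2) The formula defines a norm on $M\otimes_KE$ with graded ring $(\gr E)[X]/(X^m-a\bar\pi)$, for some $a\in k^*$. This ring is reduced. So the norm is power-multiplicative, and equals the spectral norm.
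\end{proof}

\subsection{Kernels of bounded homomorphisms}
For $\alpha\in\Q^n$ and a power series $f=\sum a_Ix^I$ in $n$ variables, put $v_\alpha(f)=\inf_I(v(a_I)+\langle I,\alpha\rangle)$. Inequalities between tuples are meant componentwise.

A \emph{weighted formal group} $(W,\alpha)$ is given by a commutative formal group law over $K$ whose valuation $v_{(\alpha,\alpha)}$ is at least $\alpha$. In other words, the law becomes integral after rescaling the coordinates by elements of valuations $\alpha_i$. The tuples $a\in(K^t)^n$ with $v(a_i)>\alpha_i$ for all $i$ form a group $W^+$. A homomorphism $\partial:(W,\alpha)\to(Q,\beta)$ is \emph{bounded} if $v_\alpha(\partial)\geq\beta$.

A \emph{curve} in $W$ is a tuple $\psi\in(TE[[T]])^n$ with $E$ admissible. Curves are added with the group law. For $r\in\Q$, we say that $\psi$ is \emph{$r$-bounded} if $v_r(\psi)\geq\alpha$. If $v(z_i)=\alpha_i$ in a Gauss extension, then
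\begin{equation}\label{eq-generic}
v_\alpha(f)=v_0\big(f(z_1T,\ldots,z_nT)\big).
\end{equation}
So bounds on power series can be tested on curves.

\begin{theorem}\label{thm-kernel}
Let $\partial:(W,\alpha)\to(Q,\beta)$ be a bounded homomorphism. There exist a weighted formal group $F$ and a bounded homomorphism $\iota:F\to W$, injective on Lie algebras, with the following properties.
\begin{enumerate}
\item For every admissible $E$ and every $r\in\Q$, the map $\iota$ identifies the $r$-bounded curves in $F$ with the $r$-bounded curves in $W$ that are killed by $\partial$.
\item The group $\iota(F^+)$ has finite index in the kernel of $W^+\to Q^+$.
\end{enumerate}
\end{theorem}

We prove this by shrinking the target. For rational $\lambda\geq0$, the pair $(Q,\beta+\lambda)$ is again weighted. The initial forms of its law define a formal group $\bar Q_\lambda$ over $\gr K$, which is additive if $\lambda>0$. Let $C_\lambda(r)$ consist of the curves $\psi$ in $W$ with
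$$v_r(\psi)\geq\alpha,\qquad v_r(\partial\psi)\geq\beta+\lambda.$$
Over each $E$, they form a group. The \emph{symbol} of $\psi\in C_\lambda(r)$ is the curve in $\bar Q_\lambda$ obtained as follows: in the $l$-th coordinate of $\partial\psi$, replace the coefficient of $T^m$ by its class in the degree $\beta_l+\lambda-mr$ part of $\gr E$. Symbols are compatible with sums and substitutions.

A curve $\gamma$ is \emph{$p$-typical} if $\sum_{\zeta^h=1}\gamma(\zeta T)=0$ for all primes $h\neq p$. The product over all $h$ of the projectors $\gamma\mapsto\gamma-\frac1h\sum_{\zeta^h=1}\gamma(\zeta T)$ converges $T$-adically. It makes a curve $p$-typical, and it preserves tangent vectors and $r$-boundedness. The class of $p$-typical curves is stable under sums and under substitutions $T\mapsto aT^{p^i}$. The $T$-adic order of the symbol of such a curve is a power of $p$ or $\infty$, since a leading term of degree divisible by $h$ would survive in the sum over $\zeta$.

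\begin{definition}
A frame of level $\lambda$ consists of numbers $\rho_1,\ldots,\rho_n\in\Q$ and $p$-typical curves $\gamma_i\in C_\lambda(\rho_i)$ over $K$, whose tangent vectors $\xi_i$ form a basis of $\Lie W$, subject to the following condition. If $\psi\in C_\lambda(r)$ has leading term $(\sum a_i\xi_i)T^m$, then $v(a_i)+mr\geq\rho_i$ for all $i$.
\end{definition}

The $p$-typical parts of the coordinate axes form a frame of level $0$, with $\rho=\alpha$. Given a frame, every curve has a unique expression $\sum\gamma_i(f_i)$ with $f_i\in TE[[T]]$. By determining the $f_i$ one degree at a time, one sees that the condition in the definition is equivalent to
\begin{equation}\label{eq-frame}
\sum\gamma_i(f_i)\in C_\lambda(r)\iff v_r(f_i)\geq\rho_i\ \text{ for all }i.
\end{equation}
By \eqref{eq-generic}, the group law of $W$ in the coordinates $x\mapsto\sum\gamma_i(x_i)$ is therefore weighted, with weights $\rho$.

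A \emph{move} replaces one curve $\gamma_j$ by $\gamma_j+\sum_{i\neq j}\gamma_i(a_iT^{m_i})$, where $a_i\in K$, the $m_i$ are powers of $p$, and $v(a_i)+m_i\rho_j\geq\rho_i$. It is immediate from the definition that the result is again a frame.

Let $c_iT^{q_i}$ be the leading term of the symbol of $\gamma_i$, with $q_i=\infty$ if the symbol is zero. We call $i$ \emph{active} if $q_i<\infty$. The frame is \emph{reduced} if the active pairs $(c_i,q_i)$ are anisotropic. Its \emph{type} is the tuple of the $q_i$ in increasing order. Types are well-ordered lexicographically.

\begin{lemma}\label{lem-reduce}
Every frame can be changed into a reduced frame of the same level by a $T$-adically convergent sequence of moves.
\end{lemma}
\begin{proof}
We maintain a set $I$ of indices whose pairs are anisotropic, starting with $I=\emptyset$. Take an active $j\notin I$ with $q_j$ minimal. If the pairs indexed by $I\cup\{j\}$ are anisotropic, add $j$ to $I$.

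Otherwise, take a non-trivial relation and pass to a homogeneous component. Non-zero homogeneous elements of $\gr K$ are units, so we obtain
$$c_j+\sum_{i\in I}c_i\bar a_i^{\,q_i}=0$$
with $\bar a_i$ homogeneous of degree $\rho_i-\rho_jq_j/q_i$. Note that $q_i\leq q_j$ for $i\in I$. Lift $\bar a_i$ to $a_i\in K$, and add $\sum_{i\in I}\gamma_i(a_iT^{q_j/q_i})$ to $\gamma_j$. This move increases $q_j$.

If the process does not stop, then $I$ stabilizes and $q_j\to\infty$ for all $j\notin I$. The exponents $q_j/q_i$ then tend to infinity. So the curves converge, their tangent vectors are eventually constant, and the limit is a reduced frame.
\end{proof}

For a reduced frame of level $\lambda_0$, we put $\rho_i(\lambda)=\rho_i+(\lambda-\lambda_0)/q_i$. The \emph{end} of the frame is the supremum $\lambda_1\leq\infty$ of the rational $\lambda\geq\lambda_0$ such that $\gamma_i\in C_\lambda(\rho_i(\lambda))$ for all $i$. We read $c_iT^{q_i}$ as $0$ when $q_i=\infty$.

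\begin{lemma}\label{lem-prop}
We have $\lambda_1>\lambda_0$. If $\lambda_1$ is finite, it lies in a discrete subgroup of $\Q$ that depends only on $\beta$, $\lambda_0$ and the $\rho_i,q_i$.

For rational $\lambda\in\,]\lambda_0,\lambda_1]$, the pairs $(\gamma_i,\rho_i(\lambda))$ form a frame of level $\lambda$. The symbol of $\gamma_i$ at level $\lambda$ is $c_iT^{q_i}$ if $\lambda<\lambda_1$. At level $\lambda_1$, it is $c_iT^{q_i}$ plus terms of degree less than $q_i$.
\end{lemma}
\begin{proof}
Let $a$ be the coefficient of $T^m$ in the $l$-th coordinate of $\partial\gamma_i$. The function
$$\lambda\mapsto v(a)+m\rho_i(\lambda)-\beta_l-\lambda$$
is affine of slope $m/q_i-1$. Its value at $\lambda_0$ lies in a fixed discrete group. This value is non-negative, and positive if $m<q_i$. Only finitely many negative slopes occur, and $\lambda_1$ is the first zero of one of the decreasing functions. This proves the claims about $\lambda_1$ and the symbols.

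Let $\psi=\sum\gamma_i(f_i)\in C_\lambda(r)$. Let $\lambda'$ be maximal such that $v_r(f_i)\geq\rho_i(\lambda')$ for all $i$. By \eqref{eq-frame}, $\lambda'\geq\lambda_0$. Suppose that $\lambda'<\lambda$. Then the symbol of $\psi$ at level $\lambda'$ vanishes. On the other hand, the initial form $\bar f_i$ of $f_i$ in degree $\rho_i(\lambda')$ is non-zero for some active $i$. Among the active indices, consider those for which $q_i\,\mathrm{ord}_T\bar f_i$ is minimal, and let $b_i$ be the leading coefficient of $\bar f_i$. In this minimal degree, the symbol of $\psi$ has coefficient $\sum c_ib_i^{q_i}$. This is non-zero by Lemma \ref{lem-adm}, a contradiction.
\end{proof}

\begin{lemma}\label{lem-wall}
Every reduced frame can be replaced by a reduced frame of the same level and type, with end $\lambda_1$, such that either $\lambda_1=\infty$ or there is a reduced frame of level $\lambda_1$ of strictly smaller type.
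\end{lemma}
\begin{proof}
Suppose that the given frame has level $\lambda_0$, pairs $(c_i,q_i)$ and finite end $\lambda_1$. Run the algorithm of Lemma \ref{lem-reduce} at level $\lambda_1$, writing $o_j$ for the current order of the $j$-th symbol. Among the indices of minimal order, give priority to those with $o_j=q_j$.

As long as $o_i=q_i$ for all $i\in I$, the symbols indexed by $I$ are the monomials $c_iT^{q_i}$. Since $\bar Q_{\lambda_1}$ is additive, a move then deletes the lowest term of one symbol and changes no other term. It never deletes $c_jT^{q_j}$, because the original pairs are anisotropic.

Suppose that an index $j$ with $o_j<q_j$ enters $I$ at some point. The first time this happens, our priority rule ensures that $I=\{i\,|\,q_i\leq o_j\}$ just before $j$ is added. The final type begins with these $q_i$, followed by $o_j$. Hence it is smaller than the original type, and we are done.

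In the remaining case, the final symbols at level $\lambda_1$ are exactly the $c_iT^{q_i}$. Each term $\gamma_i(a_iT^{o/q_i})$ added to a curve $\gamma_j$ has $o<q_j$, so that
$$v(a_i)+\frac{o}{q_i}\rho_j(\lambda_0)-\rho_i(\lambda_0)\geq\frac{\lambda_1-\lambda_0}{q_i}\Big(1-\frac{o}{q_j}\Big)\geq\varepsilon:=\frac{\lambda_1-\lambda_0}{2q},$$
where $q$ is the largest finite $q_i$. Thus $\gamma_j$ changes by a curve $\delta$ with
$$v_{\rho_j}(\delta)\geq\alpha+\varepsilon,\qquad v_{\rho_j}(\partial\delta)\geq\beta+\lambda_0+\varepsilon.$$
The new curves form a reduced frame of level $\lambda_0$ with the same $\rho_i$, $q_i$ and $c_i$, and its end is larger than $\lambda_1$.

Now repeat the procedure. If we are never done, the ends tend to infinity by the discreteness in Lemma \ref{lem-prop}, and so does $\varepsilon$. The curves then converge to a reduced frame of level $\lambda_0$, of the same type, with end $\infty$.
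\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-kernel}]
Lemmas \ref{lem-reduce} and \ref{lem-wall} give a finite chain of reduced frames. The first has level $0$, each one ends at the level of the next, and the last has end $\infty$. In the last frame, the inactive curves are killed by $\partial$. If an $r$-bounded curve $\sum\gamma_i(f_i)$ is killed by $\partial$, then $v_r(f_i)\geq\rho_i(\lambda)$ for all large $\lambda$, so that $f_i=0$ for active $i$. By \eqref{eq-generic} and \eqref{eq-frame}, the sum $\iota(x)=\sum\gamma_i(x_i)$ over the inactive indices parametrizes a formal subgroup $F$, with weights $\rho_i$, that satisfies (1).

For a frame of level $\lambda$, let $D_\lambda$ be the set of points $\sum\gamma_i(a_i)$ with $a_i\in K^t$ and $v(a_i)>\rho_i$. By \eqref{eq-frame}, these are the values at $T=1$ of the curves in $C_\lambda(r)$ over the fields $K(d)$, for $r<0$. So $D_\lambda$ is a group that does not depend on the frame, and $D_0=W^+$. Let $X$ be the kernel of $W^+\to Q^+$.

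Take a frame in our chain, of level $\lambda_0$ and end $\lambda_1$, and a point $x=\sum\gamma_i(a_i)$ of $X\cap D_{\lambda_0}$. Let $\lambda'>\lambda_0$ be maximal such that $v(a_i)\geq\rho_i(\lambda')$ for all $i$. If $\lambda'<\lambda_1$, the initial form of the equation $\partial x=0$ is a non-trivial relation $\sum c_i\bar a_i^{\,q_i}=0$. This is impossible, so $\lambda'\geq\lambda_1$. For the last frame, this says that $X\cap D_{\lambda_0}=\iota(F^+)$.

If $\lambda_1$ is finite, let $\bar a_i$ be the class of $a_i$ in degree $\rho_i(\lambda_1)$. It lies in a $k$-vector space of dimension at most one, and it vanishes for inactive $i$. The $\bar a_i$ satisfy $\sum s_i(\bar a_i)=0$, where $s_i$ is the symbol of $\gamma_i$ at level $\lambda_1$. Give the $i$-th active variable degree $1/q_i$. The top degree part of this polynomial system is $\sum c_i\bar a_i^{\,q_i}$, which has no non-trivial zero over the algebraically closed field $k$. Hence the system has finitely many solutions.

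Subtraction in the coordinates of the frame is bounded for both $\rho(\lambda_0)$ and $\rho(\lambda_1)$, and it vanishes on the diagonal. So two points with the same $\bar a_i$ differ by an element of $D_{\lambda_1}$. Therefore $X\cap D_{\lambda_1}$ has finite index in $X\cap D_{\lambda_0}$, and (2) follows.
\end{proof}

\subsection{Formal groups with Galois action}
By a \emph{$\Gamma$-formal group} we mean a commutative formal Lie group $\cF$ over $R_L$ with a semilinear action of $\Gamma$. The formal group $\cF_L$ descends to a formal group $F$ over $K$. For $d\in\N'$, let $\cF(d)$ be the group of $\Gamma$-invariant points of $\cF$ with topologically nilpotent coordinates in $L\otimes_KK(d)$.

\begin{cor}\label{cor-coord}
There are coordinates $x_i$ on $F$ and numbers $j_i\in\Q$ that make $F$ a weighted formal group with weights $-j_i$, such that the following holds.
\begin{enumerate}
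\item A curve in $F$ over $E$ is $r$-bounded if and only if its coordinates in $\cF$ satisfy $v_r\geq0$ over every factor of $L\otimes_KE$.
\item The image of $F^+$ in $\bigcup_d\cF(d)$ has finite index.
\end{enumerate}
\end{cor}
\begin{proof}
Let $W$ be the Weil restriction of $\cF_L$ to $K$. Write the coordinates of $\cF$ as $z_i=\sum_{0\leq a<[L:K]}x_{ia}\pi_L^a$, and give $x_{ia}$ the weight $-a/[L:K]$. Then $W$ is weighted, and $\Gamma$ acts on it by bounded automorphisms. By Lemma \ref{lem-adm}, a curve in $W$ is $r$-bounded exactly when all $z_i$ satisfy $v_r\geq0$ on it.

Apply Theorem \ref{thm-kernel} to the map $W\to\prod_{\gamma\in\Gamma}W$ given by $w\mapsto(\gamma w-w)_\gamma$. The resulting formal group is contained in $F$. Every tangent vector of $F$ is the trace of a tangent vector of $\cF_L$. It is therefore tangent to the sum of the conjugates of a linear curve, and this sum is $r$-bounded for large $r$. So we get all of $F$.
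\end{proof}

By (1), the valuation $\min_i(v(x_i)+j_i)$ on $\Lie F$ is intrinsic. Hence so is the family of the $j_i$ modulo $\Z$. We call them the \emph{jumps} of $\cF$. Rescaling the $x_i$ by powers of $\pi$, we may choose their representatives freely.

\section{N\'eron models and tame base change}\label{sec-neron}
We apply Corollary \ref{cor-coord} to the formal group of $\cS$, so that $F$ is the formal group of $G$. We take $j_1,\ldots,j_g$ in $[0,1[$ and put $c=\sum j_i$. Let $e$ be the least common denominator of the $j_i$. We write $e=e'q$, with $e'\in\N'$ and $q$ a power of $p$.

\subsection{The identity component}
\begin{prop}\label{prop-lie}
Let $E$ be admissible, and let $b_i\in E$ have the least valuation that is at least $-j_i$. Then the $x_i/b_i$ are formal coordinates on $\cG_E$ along the unit section. In particular, the $j_i$ are the jumps of $G$, and
$$c=c_{tame}(G),\qquad ord_G(d)=\sum_i\lfloor dj_i\rfloor.$$
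\end{prop}
\begin{proof}
We claim that a curve over $E$ is $0$-bounded if and only if it comes from an $R_E[[T]]$-point of $\cG_E$. Let $R'$ be the normalization of $R_E$ in $L\otimes_KE$. The ``if'' part follows from the base change morphism $\cG_E^o\times R'\to\cS\times R'$. Conversely, a $0$-bounded curve is a point of $\cS(R'[[T]])$ whose image in $G(R'[[T]][1/\pi])$ is $\Gamma$-invariant. It descends to $G(R_E[[T]][1/\pi])$, and (N1) proves the claim.

Now apply the claim over the unramified Gauss extension of $E$ in $g$ variables. By \eqref{eq-generic}, the change of variables between the $x_i/b_i$ and any formal coordinates on $\cG_E$ is integral in both directions. The last assertions follow from (N2).
\end{proof}

It follows that $F^+$ embeds in $G(K^t)$. Its image $D$ is the union of the kernels of reduction of the $\cG(d)$, so that
\begin{equation}\label{eq-limit}
G(K^t)/D=\varinjlim_d\cG(d)^{lft}_s(k).
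\end{equation}
The group $D$ is uniquely $\ell$-divisible.

The following lemma rests on an overconvergent lifting, as in Monsky--Washnitzer theory.

\begin{lemma}\label{lem-contract}
Let $E$ be admissible, with uniformizer $\varpi$, and let $f:\A^1\to(\cG_E)_s^o$ be a morphism over its residue field. If $d\in\N'$ is large and $E'=E(\varpi^{1/d})$, then the composition of $f$ with $(\cG_E)_s\to(\cG_{E'})_s$ is constant.
\end{lemma}
\begin{proof}
The scheme $\cG_E^o$ is quasi-projective \cite[6.4.1]{BLR}, so it carries a vector bundle torsor with affine total space \cite[1.5]{Jo}. The map $f$ lifts to this torsor. Moreover, every smooth affine scheme is a retract of a standard smooth one \cite[07CH]{St}. So $f$ lifts along a morphism $Y\to\cG_E^o$, where $Y\subset\A^m_{R_E}$ is given by equations $h_1=\cdots=h_r=0$ and some $r\times r$ Jacobian minor $J$ is invertible on $Y$.

Lift the coordinates of $\A^1\to Y$ to polynomials $y\in R_E[T]^m$. Then $h_i(y)\in\varpi R_E[T]$ and $J(y)\in R_E^*+\varpi R_E[T]$. Put $T'=\varpi^{1/d}T$. As $d\to\infty$, the Gauss valuation of a fixed polynomial with respect to $T'$ tends to that with respect to $T$. So, for large $d$, Newton's method gives a solution $y'$ of the equations in the Tate algebra $E'\langle T'\rangle$, with $y'-y$ topologically nilpotent.

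By (N1), $y'$ defines a point of $\cG^{lft}_{E'}(R_{E'}[[T']])$. Substituting $T'=\varpi^{1/d}T$ yields an $R_{E'}[[T]]$-point with constant reduction. This point is also the image of $y'\in Y(R_{E'}[[T]])$, whose reduction is the expansion of our lift of $f$ at $T=0$.
\end{proof}

Let $B(d)$ be the quotient of $\cG(d)_s^o$ by its unipotent radical, and put $B=B(e')$.

\begin{prop}\label{prop-B}
The base change morphism induces an isomorphism $B(\gcd(d,e))\cong B(d)$. There is a $\sigma$-equivariant exact sequence
\begin{equation}\label{eq-seq}
0\to B(k)\to G(K^t)/D\to\varinjlim_d\Comp(G(d))\to0.
\end{equation}
\end{prop}
\begin{proof}
The unipotent radical of $\cG(d)^o_s$ is an affine space. By (N2) and Lemma \ref{lem-contract}, it is the kernel of $\cG(d)_s\to\cG(dm)_s$ once $m$ is sufficiently divisible. So $B(d)$ embeds in $\cG(dm)_s$, and $B(d)\to B(d')$ is a closed immersion whenever $d\,|\,d'$.

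The dimension of $B(d)$ is the rank of $\Lie\cG(d)_s\to\Lie\cG(dm)_s$. By Proposition \ref{prop-lie}, this is the number of $i$ with $\lfloor dmj_i\rfloor=m\lfloor dj_i\rfloor$. For large $m$, this condition means that $dj_i\in\Z$, so it depends only on $\gcd(d,e)$. This gives the first claim, and the second follows from \eqref{eq-limit}.
\end{proof}

\subsection{The component group}
Let $\Pi$ be the $p$-primary torsion subgroup of $\varinjlim_d\Comp(G(d))$, and let $\phi'(d)$ be the prime-to-$p$ part of $\phi(d)$. For tamely ramified abelian varieties, the growth of $\phi(d)$ was determined in \cite{HNcomp}.

\begin{prop}\label{prop-comp}
The group $\Pi$ is finite, and the $p$-primary torsion of $\Comp(G(d))$ is $\Pi^{\sigma^d}$. If $a=\gcd(d,[L:K])$, then $\phi'(d)=(d/a)^{t(a)}\phi'(a)$.
\end{prop}
\begin{proof}
The norm induces a map $\Comp(G(dm))\to\Comp(G(d))$. Its compositions with base change are multiplication by $m$ and the sum over the Galois group. So $\Comp(G(d))\otimes\Z_{(p)}$ is the group of $\sigma^d$-invariants in $\Comp(G(dm))\otimes\Z_{(p)}$. This proves the second claim.

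For the finiteness of $\Pi$, we may replace $K$ by $L^P$, so that $\Gamma=P$. Let $G^0\subset G^1\subset G(K^t)$ be the groups of points that reduce into the identity component over some $K(d)$, respectively over some $LK(d)$. The kernel of the reduction map $G^1\to S(k)^P$ contains $D\subset G^0$ with finite index, by Corollary \ref{cor-coord}. The Weil restriction of $\cS$ to $R$ has connected fibers, so norms of points of $\cS(R_L)$ lie in $G^0$. Hence the image of $G^0$ contains $|P|\cdot S(k)^P$, which has finite index in $S(k)^P$. We conclude that $G^1/G^0$ is finite. This group is the kernel of
$$\varinjlim_d\Comp(G(d))\to\varinjlim_d\Comp(G_{LK(d)}).$$
As $G_L$ has semi-abelian reduction, the transition maps on the right become isomorphisms after tensoring with $\Z_{(p)}$ (see \cite[IX.11]{SGA7} for the abelian part and \cite[10.1.7]{BLR} for the extension by a split torus). So the $p$-primary torsion on the right is finite, and therefore $\Pi$ is finite.

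Put $\Lambda=(T_\ell G)^P$. The $\ell$-primary torsion of $\Comp(G(d))$ is the quotient of $G(K(d))[\ell^\infty]$ by its maximal divisible subgroup. By the snake lemma,
\begin{equation}\label{eq-ell}
\Comp(G(d))[\ell^\infty]\cong\big(\Lambda/(\sigma^d-1)\Lambda\big)_{tors}.
\end{equation}
Put $s=\sigma^a$ and $m=d/a$. The eigenvalues of $s$ are roots of unity of order prime to $m$. If $\zeta\neq1$ is one of them, then $1+\zeta+\cdots+\zeta^{m-1}$ is a unit. By (N3), the eigenvalue $1$ has multiplicity $t(a)$ on $(s-1)\Lambda$. So the index of $(s^m-1)\Lambda$ in $(s-1)\Lambda$ is the $\ell$-part of $m^{t(a)}$. This holds for every $\ell\neq p$, and the formula follows.
\end{proof}

\section{Jumps and monodromy eigenvalues}\label{sec-mon}
\subsection{A limit fiber with $\mu_e$-action}
The group $B$ sees only the jumps in $\Z_{(p)}$. We now construct a group that sees all of them. Recall that $\mu_e=\mu_{e'}\times\mu_q$, where $\mu_q$ is infinitesimal over $k$.

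\begin{prop}\label{prop-H}
There is a smooth connected commutative $k$-group $H$ with an action of $\mu_e$, and a generator of $\mu_{e'}(k)$, again denoted by $\sigma$, such that the following holds.
\begin{enumerate}
\item The eigenvalues of $\sigma$ on $\Lie H$ have orders $\tau'(j_1),\ldots,\tau'(j_g)$.
\item No non-zero $\mu_q$-stable subgroup of $H$ is a vector group with linear $\mu_q$-action.
\item There is a $\sigma$-equivariant injective homomorphism $H^{\mu_q}(k)\to G(K^t)/D$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the regular scheme
$$\Sigma=\Spec R[s,u,u^{-1}]/(s^eu-\pi),$$
on which $\Gm$ acts with weights $1$ on $s$ and $-e$ on $u$. It is the union of $\Sigma_K=\Spec K[s^{\pm1}]$ and the divisor $\Sigma_0=\Spec k[u^{\pm1}]$. Let $O$ be the local ring at the generic point of $\Sigma_0$. Its completed fraction field $E$ is the Gauss extension of $K$ with $v(s)=1/e$. Let $\mathcal N$ be the identity component of the N\'eron model of $G_{K(s)}$ over $O$.

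Let $Z$ be the intersection of the inverse images of $\Spec O$ under the projection and the action $\Gm\times\Sigma\to\Sigma$. Through either map, $Z$ is a localization of a smooth $O$-scheme. By the N\'eron mapping property, the identity of $G$ extends to an isomorphism between the two pull-backs of $\mathcal N$ to $Z$. It satisfies the cocycle condition because it does so generically.

Spread these data out over an affine open neighbourhood of the generic point of $\Sigma_0$. Its translates under $R^*$ cover $\Sigma$, since the closed points of $\Sigma_K$ and $\Sigma_0$ have infinite orbits. By gluing, we get a smooth separated $\Gm$-equivariant group scheme $\cH$ over $\Sigma$ with connected fibers. It restricts to $\mathcal N$ over $O$ and to $G\times_K\Sigma_K$ over $\Sigma_K$, where $\Gm$ acts trivially on $G$. Let $H$ be its fiber at $(s,u)=(0,1)$. The stabilizer $\mu_e$ of this point acts on $H$.

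(1) The functions $T_i=s^{ej_i}x_i$ are formal coordinates on $\cH$ over $\Sigma_K$. By Proposition \ref{prop-lie}, they are formal coordinates over $O$ as well. As $\Sigma$ is normal, they are formal coordinates everywhere. The weight of $T_i$ is $ej_i$, so that (1) holds for any generator of $\mu_{e'}(k)$.

(2) The field $E_1=E(u^{1/e'})$ is unramified over $E$, and its value group contains all the $j_i$. By Proposition \ref{prop-lie}, the base change morphism from $E_1$ to any finite tame extension is \'etale. Lemma \ref{lem-contract} then shows that every morphism $\A^1\to(\cG_{E_1})^o_s$ is constant.

On the other hand, $\cH|_{\Sigma_0}=(\Gm\times H)/\mu_e$. So $(\cG_{E_1})_s^o$ is the generic fiber of $(\Gm\times H)/\mu_q\to\Gm/\mu_q$. A subgroup as in (2) would give a non-zero vector bundle inside this family, hence an affine line in its generic fiber.

(3) The locus $u=1$ in $\Sigma$ is $\mu_e$-stable. It is the spectrum of the discrete valuation ring $R'=R[s]/(s^e-\pi)$, and the $\mu_q$-invariants in $R'[1/\pi]$ form the field $K(e')$. Hence the $\mu_q$-equivariant sections of $\cH$ over $R'$ form a subgroup $M$ of $G(K(e'))$. The group $\mu_{e'}$ acts on $M$ as the Galois group of $K(e')/K$, and we choose its generator to match $\sigma$.

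The reduction map $M\to H^{\mu_q}(k)$ is surjective. Indeed, the completed local ring of $\cH_{R'}$ at a fixed point is $\Z/q\Z$-graded, with homogeneous maximal ideal. So it has the form $R'[[z_1,\ldots,z_g]]$ with homogeneous $z_i$, and $z=0$ is an equivariant section.

An element of the kernel is given by values $T_i\in sR'$ for which the $x_i$ are $\mu_q$-invariant. This means that $x_i\in K(e')$ and $v(x_i)>-j_i$. So the kernel is $D\cap G(K(e'))$, which proves (3).
\end{proof}

\subsection{The eigenvalue attached to a jump}
\begin{theorem}\label{thm-jump}
For every jump $j$ of $G$, the integer $\tau'(j)$ is the order of an eigenvalue of $\sigma$ on $V_\ell B$ or on $\Pi[p]\otimes_{\mathbb F_p}k$.
\end{theorem}
\begin{proof}
Put $n=\tau'(j)$ and $\Psi(X)=(X^{e'}-1)/\Phi_n(X)$. Let $H_n$ be the image of $\Psi(\sigma)$ on $H$. It is smooth, connected, $\mu_e$-stable and killed by $\Phi_n(\sigma)$. It is non-zero because $\Psi(\sigma)$ is non-zero on $\Lie H$, by Proposition \ref{prop-H}(1). We will use twice that the connected group $\mu_q$ acts trivially on every \'etale $k$-scheme.

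\textit{Case 1: $H_n$ is not unipotent.} Then $V_\ell H_n\neq0$. The $\ell$-power torsion of $H_n$ is fixed by $\mu_q$, so it embeds in $G(K^t)/D$. Since $D$ is uniquely $\ell$-divisible, $V_\ell H_n$ embeds in $V^{\sigma^{e'}}=V_\ell B$. This gives an eigenvalue of order $n$.

\textit{Case 2: $H_n$ is unipotent.} Let $U$ be the last non-zero group among the $p^iH_n$. It is smooth, connected and killed by $p$, so that $U\cong\Ga^r$ as a group \cite[B.1.18]{CGP}. The action of $\mu_q$ defines a $\Z/q\Z$-grading on the additive functions on $U$. Choose $r$ homogeneous additive functions whose differentials form a basis of $(\Lie U)^\vee$. They define an equivariant \'etale isogeny from $U$ to a vector group with linear action. By Proposition \ref{prop-H}(2), it is not an isomorphism. Its kernel is \'etale, so it is fixed by $\mu_q$.

Proposition \ref{prop-H}(3) now gives a non-zero $x\in G(K^t)/D$ with $px=0$ and $\Phi_n(\sigma)x=0$. We use the sequence \eqref{eq-seq}. If the image of $x$ in $\Pi[p]$ is non-zero, we are done. Otherwise $x\in B(k)$. Since $\Phi_n$ and $\Psi$ are coprime modulo $p$, we have $\Psi(\sigma)x\neq0$. So $\Psi(\sigma)$ is non-zero on the semi-abelian variety $B$, and hence on $V_\ell B$. Again we find an eigenvalue of order $n$.
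\end{proof}

To pass from the jumps to their sum, we need an elementary lemma.

\begin{lemma}\label{lem-sums}
If $n\notin\mathcal E$, then every element of $\Z/n\Z$ is a (possibly empty) sum of distinct units.
\end{lemma}
\begin{proof}
The number of ordered pairs of units with sum $r$ is a product over the prime powers $h^a$ that exactly divide $n$. The factor is $h^{a-1}(h-1)$ if $h\,|\,r$, and $h^{a-1}(h-2)$ otherwise. If $n$ is odd and $r$ is not a unit, there are at least two such pairs, and at most one has equal entries. This settles odd $n$.

Let $n$ be even. Every even $r$ is the sum of at least
$$m=\frac n2\prod_{h|n,\ h>2}\Big(1-\frac2h\Big)$$
pairs of units. At most two of these have equal entries, and at most two contain $1$. So if $m\geq5$, both $r$ and $r+1$ are sums of distinct units. We have $m\leq4$ only for $n\in\mathcal E\cup\{2,8,24\}$.

The set of sums is stable under multiplication by units, so it suffices to represent the divisors of $n$. The case $n=2$ is clear. Modulo $8$, we have $2=3+7$ and $4=1+3$. Modulo $24$, we have $2=7+19$, $3=1+7+19$, $4=5+23$, $6=1+5$, $8=1+7$ and $12=1+11$.
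\end{proof}

\begin{cor}\label{cor-fiber}
Let $d\in\N'$ be a multiple of $e'$ such that $\sigma^d$ acts trivially on $\Pi$. For every jump $j$, the roots of $\Phi_{\tau'(j)}$ are eigenvalues of $\sigma$ on $H^0(\cG(d)_s,\Q_\ell)$ or on $H^1(\cG(d)_s,\Q_\ell)$. If no eigenvalue of $\sigma$ on $V$ has order in $\mathcal E$, then the roots of $\Phi_{\tau'(c)}$ are eigenvalues on $H^*(\cG(d)_s,\Q_\ell)$.
\end{cor}
\begin{proof}
Translations by points of $\cG(d)^o_s$ act trivially on cohomology. This gives an equivariant isomorphism
$$H^*(\cG(d)_s,\Q_\ell)\cong H^0(\cG(d)_s,\Q_\ell)\otimes{\textstyle\bigwedge^*}(V_\ell B)^\vee.$$
Let $m\in\N'$ be the order of $\sigma$ on $\Pi[p]\subset\pi_0(\cG(d)_s)$. Decompose $\Pi[p]$ into simple $\sigma$-modules. An element with a non-zero entry in each of them has an orbit of length $m$. So all $m$-th roots of unity are eigenvalues on $H^0$. The characteristic polynomial on $V_\ell B$ is a product of cyclotomic polynomials, and the first claim follows from Theorem \ref{thm-jump}.

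Let $n_1,\ldots,n_r$ be the distinct orders of the eigenvalues on $V_\ell B\subset V$. If none lies in $\mathcal E$, Lemma \ref{lem-sums} shows that each $n_i$-th root of unity is a product of distinct roots of $\Phi_{n_i}$. Hence every root of unity of order dividing $\mathrm{lcm}(m,n_1,\ldots,n_r)$ is an eigenvalue on $H^*$. By Theorem \ref{thm-jump}, $\tau'(c)$ divides this number.
\end{proof}

\section{The case of an ordinary wild part}\label{sec-ord}
For a $\Gamma$-formal group $\cF$, let $c^+(\cF)$ be the sum of its jumps, now represented in $]0,1]$. We compute this number for formal tori. The result is a tame counterpart of the conductor formula of Chai and Kappen \cite{CK}. For algebraic groups, an additivity statement like Lemma \ref{lem-add} is proved in \cite{OV}.

We call $\cF$ \emph{tame} if it comes from a formal group over $R_L^P$ with a semilinear action of $\Gamma/P$. In that case we can choose coordinates $z_i$ over $R_L^P$ that are eigenvectors for $\sigma$. They have the form $z_i=\pi^{a_i}x_i$ with $x_i$ invariant and $a_i\in\Z_{(p)}\cap\,]0,1]$. The $a_i$ are the jumps of $\cF$, and $\sigma$ acts on the cotangent space of $\cF_s$ with eigenvalues $\sigma(\pi^{a_i})/\pi^{a_i}$. In particular,
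\begin{equation}\label{eq-tame}
\tau(c^+(\cF))\ \text{ is the order of }\ \det(\sigma\,|\,\Lie\cF_s).
\end{equation}

The $\Gamma$-formal tori are the groups $X\otimes_{\Z_p}\widehat{\mathbb G}_m$, with $X$ a $\Z_p[\Gamma]$-lattice. For these we write $c^+(X)$.

\begin{lemma}\label{lem-add}
If $0\to\cF_1\to\cF_2\to\cF_3\to0$ is an exact sequence of $\Gamma$-formal groups and $\cF_1$ is a formal torus, then $c^+(\cF_2)=c^+(\cF_1)+c^+(\cF_3)$.
\end{lemma}
\begin{proof}
Let $d\in\N'$, and let $U$ be the group of principal units of $L'=L\otimes_KK(d)$. The cokernel of $\cF_2(d)\to\cF_3(d)$ embeds in $H^1(\Gamma,X\otimes_{\Z_p} U)$, where $X$ is the lattice of $\cF_1$. We claim that this group is finite.

The module $X$ is a direct summand of a lattice in some $\Q_p[\Gamma]^n$, and such a lattice is the completion of a $\Z[\Gamma]$-lattice $X_0$. The finite extensions of $K$ have trivial Brauer group, so $L'^*$ and $X_0\otimes L'^*$ are cohomologically trivial \cite[IX, X.7]{SeCL}. The group $X_0\otimes(L'^*/U)$ is an extension of a finitely generated group by a power of $k^*$, so its Tate cohomology is finite. The claim follows.

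Let $D_i$ be the group of $K(d)$-points in $F_i^+$. Through the Greenberg functor, it is a pro-algebraic group over $k$. The map $D_i\to\cF_i(d)$ has finite kernel, since $D_i$ lies in a closed polydisc on which the map has isolated zeros. It has finite cokernel, because the proof of Theorem \ref{thm-kernel}(2) applies equally to $K(d)$-points. By \eqref{eq-generic} the maps $F_1\to F_2\to F_3$ are bounded. So $0\to D_1\to D_2\to D_3\to0$ is a complex of pro-algebraic groups with finite homology.

Near the origin of $F_2$, choose analytic coordinates $(y,y')$ over $K$ such that $y$ restricts to the weighted coordinates of $F_1$ and $y'$ is the pull-back of those of $F_3$. For a large integer $m$, the points whose coordinates have valuation at least $m$ form a short exact sequence of subgroups $U_i\subset D_i$. Hence the dimensions of the $D_i/U_i$ are additive. For $i=1,3$ we have
$$\dim D_i/U_i=\sum_j\,(dm+\lceil dj\rceil-1),$$
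where $j\in\,]0,1]$ runs over the jumps of $\cF_i$. For $i=2$ the same formula holds up to a term $d\delta$, where $\delta$ is the valuation of a Jacobian determinant and does not depend on $d$. Taking $d=1$ gives $\delta=0$. So $\sum_j\lceil dj\rceil$ is additive for every $d$. Divide by $d$ and let $d\to\infty$.
\end{proof}

\begin{prop}\label{prop-torus}
For every $\Z_p[\Gamma]$-lattice $X$, we have
$$c^+(X)=c^+(X^P)+\tfrac12\rk(X/X^P).$$
\end{prop}
\begin{proof}
By a theorem of Swan \cite{Sw}, the Grothendieck group of $\Z_p[\Gamma]$-lattices maps isomorphically to that of $\Q_p[\Gamma]$-modules. By Lemma \ref{lem-add}, both sides of the formula are therefore additive functions of $X\otimes\Q_p$.

By Artin's theorem \cite[12.5]{SeRL}, we may assume that $X$ is induced from a cyclic subgroup. An irreducible $\Q_p$-representation of a cyclic group is the tensor product of a representation of its prime-to-$p$ part with a virtual permutation representation of its $p$-part. So it suffices to treat $X=\Ind_\Delta^\Gamma Y$, where $\Delta\cap P$ acts trivially on $Y$.

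Put $m=[\Gamma:\Delta]$. The formal $K$-group of $X$ is the Weil restriction of that of $Y$ from $L^\Delta$. By Lemma \ref{lem-adm}(2), each jump $j$ of $Y$ gives the jumps $(j+a)/m$ of $X$, for $0\leq a<m$. Hence
$$c^+(X)=c^+(Y)+\tfrac12(m-1)\rk Y.$$
The same formula applies to $X^P=\Ind_{\Delta P}^\Gamma Y'$, where $Y'$ is $Y$ viewed as a module over $\Delta P/P$. The jumps of the tame formal tori $Y$ and $Y'$ are both given by the characters in $Y\otimes k$. The two normalizations differ by a power of $p$. This family of characters is stable under $p$-th powers, because $Y$ is defined over $\Z_p$. So $c^+(Y)=c^+(Y')$, and we conclude by subtracting.
\end{proof}

\begin{theorem}\label{thm-ord}
Assume that $G$ has ordinary wild part. Then $p-1$ divides $g-b$, and
$$c\equiv c_0+\frac{g-b}2\pmod{\Z}$$
for some $c_0\in\Z_{(p)}$ whose denominator is the order of $\det(\sigma\,|\,\Lie S_0)$.
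\end{theorem}
\begin{proof}
The formal group $\widehat\cS$ is $p$-divisible. Its maximal multiplicative subgroup gives an exact sequence of $\Gamma$-formal groups
$$0\to X\otimes\widehat{\mathbb G}_m\to\widehat\cS\to\cY\to0,$$
which splits canonically over $k$. By hypothesis, $\cY_s$ maps trivially to the formal group of $S/S_0$. So $P$ acts trivially on $\cY_s$, and
$$\widehat S_0=(X^P\otimes\widehat{\mathbb G}_m)\times\cY_s.$$
In particular $g-b=\rk(X/X^P)$. This is divisible by $p-1$, as is the dimension of every non-trivial irreducible $\Q_p$-representation of a $p$-group.

The deformations of $\cY_s$ have no non-trivial automorphisms, and they are pro-represented by a power series ring over $W(k)$ \cite[4.8]{Il}. Each $\gamma\in P$ gives an isomorphism of deformations $\gamma^*\cY\cong\cY$. So the homomorphism that classifies $\cY$ takes its values in $R_L^P$, and the action of $P$ is the resulting descent datum. Thus $\cY$ is tame.

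Put $c_0=c^+(X^P)+c^+(\cY)$. The congruence follows from Lemma \ref{lem-add} and Proposition \ref{prop-torus}. The denominator of $c_0$ is given by \eqref{eq-tame}, applied to $(X^P\otimes\widehat{\mathbb G}_m)\times\cY$.
\end{proof}

\section{The motivic zeta function}\label{sec-zeta}
\subsection{The pole}
Poles and their orders are understood as in \cite[\S8]{HN}.

\begin{prop}\label{prop-pole}
The series $Z_G(T)$ lies in $\mathcal M_k[T,(1-\LL^{nc}T^n)^{-1}]$ for some $n>0$ with $nc\in\Z$. The only pole of $Z_G(\LL^{-s})$ is $s=c$, and its order is $t_{tame}+1$.
\end{prop}
\begin{proof}
Let $n$ be a common multiple of $p$, $e$, $[L:K]$ and the order of $\sigma$ on $\Pi$. Let $d=a+nm$ with $a\in\N'$, $a<n$ and $m\geq0$. By Proposition \ref{prop-lie}, $ord_G(d)=ord_G(a)+nmc$. By Proposition \ref{prop-B}, the class $[\cG(d)_s^o]=[B(d)]\LL^{g-\dim B(d)}$ is independent of $m$. By Proposition \ref{prop-comp}, $\phi(d)$ is a polynomial in $m$ of degree $t(a)$, with positive leading coefficient. Hence
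$$Z_G(T)=\sum_{a}[\cG(a)^o_s]\,\LL^{ord_G(a)}T^a\frac{f_a(\LL^{nc}T^n)}{(1-\LL^{nc}T^n)^{t(a)+1}},$$
where the $f_a$ are integral polynomials with $f_a(1)>0$.

It remains to bound the order from below. As in \cite{HN}, we apply the Poincar\'e specialization, which sends $\LL$ to $u^2$. For large real $u$, every class $[\cG(a)_s^o]$ takes a positive value. So the terms with $t(a)=t_{tame}$ cannot cancel at $T=u^{-2c}$.
\end{proof}

\subsection{The monodromy theorem}
\begin{theorem}[Monodromy theorem for semi-abelian varieties]\label{thm-main}
Let $G$ be any semi-abelian $K$-variety, of dimension $g$. Let $c=c_{tame}(G)$ be the unique pole of $Z_G(\LL^{-s})$, and let $\nu=t_{tame}+1$ be its order.
\begin{enumerate}
\item Assume that $G$ has ordinary wild part and that $p\neq2$. Then every root of $\Phi_{\tau(c)}$ is an eigenvalue of $\sigma$ on $H^b(G\times_KK^t,\Q_\ell)$, with a Jordan block of size $\nu$. If $G$ is an abelian variety, the same holds on $H^g(G\times_KK^t,\Q_\ell)$. In particular, this applies to $\exp(2\pi ic)$, for any embedding of $\Q_\ell$ in $\C$.
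\item If $G$ has ordinary wild part and $p=2$, the statement about $H^b$ holds for the roots of $\Phi_{\tau'(c)}$.
\item Let $G$ be arbitrary, and let $d\in\N'$ be sufficiently divisible. For every jump $j$ of $G$, the roots of $\Phi_{\tau'(j)}$ are eigenvalues of $\sigma$ on $H^0(\cG(d)_s,\Q_\ell)\oplus H^1(\cG(d)_s,\Q_\ell)$. Every root of $\Phi_{\tau'(c)}$ is a product of $g$ such eigenvalues.
\item In the situation of (3), the roots of $\Phi_{\tau'(c)}$ are eigenvalues of $\sigma$ on $H^*(\cG(d)_s,\Q_\ell)$, provided that no eigenvalue of $\sigma$ on $H^1(G\times_KK^t,\Q_\ell)$ has order $4$, $6$, $10$, $12$, $18$ or $30$. This condition always holds if $p=2$.
\end{enumerate}
\end{theorem}
\begin{proof}
With the notation of Theorem \ref{thm-ord}, we have $\tau(c)=\tau(c_0)$ if $p\neq2$, because $g-b$ is then even. If $p=2$, we have $\tau'(c)=\tau(c_0)$. The statements about $H^b$ now follow from Lemma \ref{lem-jordan} and (N3). Let $G$ be abelian and $p\neq2$. By the hard Lefschetz theorem, the $(g-b)/2$-th power of an ample class on $G$ embeds $H^b$ in $H^g$ as an equivariant direct summand. This proves (1) and (2).

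Parts (3) and (4) follow from Corollary \ref{cor-fiber} and the equality $c=\sum j_i$. If $p=2$, all eigenvalues of $\sigma$ have odd order.
\end{proof}

If $G$ is tamely ramified, then $b=g$ and $\tau(c)=\tau'(c)$. So (1) and (2) contain the monodromy theorem of \cite{HN}.

\subsection{Counterexamples}\label{subsec-ex}
We first compute the invariants of some Jacobians. Let $n\neq p$ be a prime. Let $C$ be the smooth proper $K$-curve with affine equation
$$y^n=x^p+\pi+\pi^2ax\qquad(a\in R),$$
where the right hand side is assumed separable, and let $J$ be its Jacobian. The closure of this equation in the weighted projective plane $\mathbb P_R(n,p,1)$ is regular and has a section at infinity. Its special fiber is a rational curve whose only singularity is the cusp $y^n=x^p$.

Resolving the cusp gives a normal crossings model with the same combinatorial data as the one of $y^n=x^p+z$ over $\C((z))$. These data determine the jumps of $J$ and the component groups of the $J(d)$, independently of the residue characteristic \cite{HNbook}; see also \cite[5.4.1]{EHN}. Over $\C((z))$, the substitution $x=z^{1/p}X$, $y=z^{1/n}Y$ gives good reduction, and it multiplies the form $x^{i-1}y^{-m}dx$ by $z^{i/p-m/n}$. So the jumps of $J$ are
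\begin{equation}\label{eq-jac}
\frac mn-\frac ip\qquad\big(1\leq m<n,\quad1\leq i\leq\lfloor pm/n\rfloor\big).
\end{equation}

Our first example shows that the hypothesis in Theorem \ref{thm-main}(1) and (2) cannot be dropped, and that $H^0$ is needed in (3).

\begin{prop}\label{prop-ex1}
Let $K=k((\pi))$ and let $n>p+1$ be a prime. The Jacobian $J$ of
$$y^n=x^p-\pi^{n(p-1)}x+\pi$$
acquires good reduction over a cyclic extension of degree $p$, and $\tau'(c_{tame}(J))=n$. Thus all eigenvalues of the absolute Galois group of $K$ on the $\ell$-adic cohomology of $J$ are $p$-th roots of unity, while the order of $\exp(2\pi ic_{tame}(J))$ is divisible by $n$.
\end{prop}
\begin{proof}
A root $\theta$ of the right hand side generates a cyclic extension of degree $p$. The substitution $x=\theta+\pi^nX$, $y=\pi^pY$ turns the equation into $Y^n=X^p-X$, which has good reduction.

By \eqref{eq-jac}, we have $c_{tame}(J)\equiv w/n$ modulo $\Z[1/p]$, where $w=\sum_{m=1}^{n-1}m\lfloor pm/n\rfloor$. We follow the proof of Voronoi's congruence. The numbers $pm-n\lfloor pm/n\rfloor$ are a permutation of $1,\ldots,n-1$. Summing their squares gives
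$$2pnw\equiv(p^2-1)\frac{n(n-1)(2n-1)}6\pmod{n^2}.$$
So $12pw\equiv p^2-1\not\equiv0\pmod n$.
\end{proof}

The failure also occurs in mixed characteristic. Over the completion of $\Q_2^{nr}$, the elliptic curve $y^2=x^3+x$ has type II, so that $c=1/6$ \cite[5.4.5]{Ed}. It has complex multiplication by $\Z[i]$ over a quadratic extension, so inertia acts on its Tate module through a $2$-group.

Our second example shows that the proviso in Theorem \ref{thm-main}(4) is needed.

\begin{prop}\label{prop-ex2}
Let $K$ be the completion of $\Q_5^{nr}$. There is a semi-abelian $K$-variety $G$ with $\tau'(c_{tame}(G))=2$, such that $-1$ is not an eigenvalue of $\sigma$ on $H^*(\cG(d)_s,\Q_\ell)$ for any $d\in\N'$.
\end{prop}
\begin{proof}
We have $K(4)=K(\zeta)$, with $\zeta$ a primitive fifth root of unity. Let $\omega$ be the character of the Galois module $\mu_5$, and let $J$ be the Jacobian of $y^2=x^5+5$. By \eqref{eq-jac}, its jumps are $1/10$ and $3/10$. As neither lies in $\Z_{(5)}$, the proof of Proposition \ref{prop-B} and (N3) show that $(V_\ell J)^P=0$. For even $d\in\N'$, the comparison with $\C((z))$ shows that $\Comp(J(d))$ has order $\Phi_5(1)=5$.

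Over $K(4)$, the ring $\Z[\zeta]$ acts on $J$. The kernel $M$ of $1-\zeta$ is generated by the class of $(0,\sqrt5)-\infty$. So it is defined over $K$, with character $\omega^2$. Put $J'=J/M$. Over $K(4)$, the isogeny $J\to J'$ is the endomorphism $1-\zeta$ of $J$, whose determinant on $\Lie J$ has valuation $1/2$. By Proposition \ref{prop-lie}, $c_{tame}$ is congruent modulo $\Z$ to the limit of the valuations of a $K$-basis of $\det\Lie$ with respect to the N\'eron lattices. Therefore
$$c_{tame}(J')\equiv\tfrac25+\tfrac12=\tfrac9{10}\pmod\Z.$$

Let $\mathbb T$ be the torus, split by $K(4)$, with cocharacter lattice
$$X=\Z[\sigma]/\big((\sigma-1)(\sigma^2+1)\big).$$
Its jumps are $0$, $1/4$ and $3/4$. Since $X/5X$ contains $\omega$, the group $M$ embeds in $\mathbb T[5]=X\otimes\mu_5$. Put $G=(\mathbb T\times J)/M$. This is an extension of $J'$ by $\mathbb T$, so Lemma \ref{lem-add} gives $c_{tame}(G)\equiv9/10$ modulo $\Z$.

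We claim that $\Pi=0$. Let $d$ be divisible by $4$, and put $\mathbb T'=\mathbb T/M$. We have an exact sequence
$$\Comp(\mathbb T(d))\to\Comp(G(d))\to\Comp(J'(d))\to0.$$
The projection $G\to\mathbb T'$ maps the middle term to the lattice $\Comp(\mathbb T'(d))$, in which $\Comp(\mathbb T(d))$ has index $5$. The $M$-torsor $\mathbb T\times J\to G$ is the pull-back of both $\mathbb T\to\mathbb T'$ and $J\to J'$. So the induced map $J'(K(d))\to\Z/5\Z$ is, up to a unit, the normalized valuation of the Kummer class in $H^1(K(d),M)\cong K(d)^*/K(d)^{*5}$.

Embed the curve in $J$ by means of $\infty$. The isogeny dual to $1-\zeta$ also has kernel $M$, and $y-\sqrt5$ has divisor $5(0,\sqrt5)-5\infty$. So $1-\zeta$ pulls back to the cover $w^5=y-\sqrt5$, which is split at $\infty$. The Kummer class of the point $(0,-\sqrt5)$ is thus $-2\sqrt5$, whose normalized valuation $d/2$ is prime to $5$. Hence $\Comp(G(d))\cong\Comp(\mathbb T'(d))$ is torsion-free, which proves the claim.

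We have $(T_\ell G)^P\cong X\otimes\Z_\ell$ for all $\ell\neq5$. If $4\,|\,d$, then $\cG(d)_s$ is connected, and the eigenvalues of $\sigma$ on its cohomology are $1$, $i$ and $-i$. If $d\equiv2\pmod4$, then $\cG(d)_s$ has two components, by \eqref{eq-ell} and Proposition \ref{prop-comp}. In that case $\sigma$ acts trivially on the components and on $V^{\sigma^d}$. If $d$ is odd, $\sigma$ acts with odd order. So $-1$ never occurs.
\end{proof}

\end{document}
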